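\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{Lagrangian fibrations of symplectic varieties and curves on symplectic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
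\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}

\begin{document}

\begin{abstract}
We consider a Lagrangian fibration of a possibly singular symplectic variety over
$\PP^n$, with Zariski dense monodromy and reduced fibers in codimension one.
For $n\geqslant 10$ we show that it is isogenous to a fibration in Jacobian or Prym
varieties of curves on a K3 or abelian surface. Under an integrality
condition the same holds for $n\geqslant 6$, and this bound is optimal.
\end{abstract}

\maketitle

\section*{Introduction}

Hilbert schemes of points on symplectic surfaces are the basic examples of
symplectic varieties. Their degenerations, constructed by Gulbrandsen--Halle--Hulek
\cite{GHH} and compared with an explicit minimal model by Nagai \cite{N}, serve as test
cases for the general theory \cite{KLSV}. Behind this lies the question of how
representative these examples are: must a symplectic variety of large dimension come from
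a surface? It is natural to allow singularities here, since they appear in minimal models
and since most known symplectic varieties are singular.

Lagrangian fibrations give access to the question. An irreducible symplectic manifold with
$b_2\geqslant5$ deforms to one fibered over $\PP^n$ \cite{EM,OA}. Sawon \cite{Saw}
recovered a K3 surface from certain fibrations in Jacobians. Recently Fu, Wang, and Zheng
\cite{FWZ} found a way to construct the surface when no curves are given. They proved that an
irreducible symplectic \emph{manifold} of dimension at least $20$ with $b_2\geqslant 23$ is a
deformation of a Hilbert scheme of a K3 surface. For smaller $b_2$, or with singularities,
the answer must be richer: it has to include the fibrations coming from abelian surfaces and
the relative Prym varieties of \cite{MT,ASF}. We show that, up to isogeny, nothing
else occurs.

\begin{MainTheorem}[=Theorem \ref{main}]
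Let $f:X\to\PP^n$ be a Lagrangian fibration of a projective symplectic variety.
Assume that the monodromy is Zariski dense in $\Sp_{2n}$, and that $X$ is smooth and the
fibers are reduced over the complement of a subset of codimension two.
Let $n\geqslant10$, or let $n\geqslant 6$ and Assumption \ref{integral} hold.
Then there are a K3 surface with at most rational double points or an abelian surface $S$,
and an ample line bundle $H$ on it, such that one of the following holds.
\begin{enumerate}[\rm (1)]
\item $\PP^n=|H|$, and $f$ is isogenous to the family of Jacobians of the curves in $|H|$
modulo its constant part.
\item $S$ has an anti-symplectic involution $\iota$ which lifts to $H$, $\PP^n$ is the
linear system of all the invariant sections, and $f$ is isogenous to the family of Prym
varieties modulo its constant part.
\end{enumerate}
\end{MainTheorem}

The constant part vanishes if $S$ is a K3 surface. There is no hypothesis on the Betti numbers
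or the Picard number of $X$. The hypotheses on the monodromy and the fibers hold for a very
general fibration of an irreducible symplectic manifold with $b_2\geqslant7$ and $n\geqslant 6$
(\cite{FWZ}, Lemma 2.2 and Proposition 2.4). Assumption \ref{integral} holds, for example, if
$H_1(X_x,\ZZ)$ has no monodromy coinvariants and the polarization type begins with $(1,1,1,1)$.
O'Grady's tenfold satisfies all these conditions and violates the conclusion, so the bound
$n\geqslant6$ cannot be lowered (Remark \ref{sharp}). As a consequence, the associated abelian
fibration is dominated by a Hilbert scheme of points (Corollary \ref{hilb}).

The theorem is a classification up to isogeny, and we do not obtain a classification up to
deformation. We say nothing for $n\leqslant5$, and we could not remove Assumption \ref{integral}
for $6\leqslant n\leqslant9$.

The framework is that of \cite{FWZ}. The sections of $f$ over a line form a lattice with finite
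monodromy. One evaluates them at a fixed point and looks for an evaluation map whose image is a
curve. The use of a root system, and of cup products to reduce to type $E$, also comes from
\cite{FWZ}; we give our own version in \S\ref{roots} and \S\ref{cup}. Three steps are new.
In \S\ref{nonlinear} we show that the discriminant is not a union of hyperplanes, where
\cite{FWZ} uses $b_2\geqslant 23$. In \S\ref{exceptional} we exclude the types $E_6,E_7,E_8$,
which are the reason for the bound $n\geqslant10$ there. The numbers used for this are degrees of
Chern--Mather classes, whose relation to Weyl groups was developed by Kr\"amer \cite{Kr}.
In \S\ref{surface} we prove that the surface has trivial canonical class, without information on
its Betti numbers or its singularities.

\section{A Lagrangian fibration restricted to lines}

\subsection{Setting}\label{setting}
We work over $\CC$ and always assume $n\geqslant6$. Let $X$ be a projective variety of dimension
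$2n$ with symplectic singularities \cite{Be}, so that its symplectic form $\sigma$ is regular on
a resolution. Let $f:X\to P=\PP^n$ be a Lagrangian fibration. Over a dense open subset
$P^\circ$ it is a torsor under an abelian scheme $A$. Let $V$ be the local system with fibers
$H_1(A_x,\QQ)$ and $\theta$ a polarization, which we also use to identify $V_x$ with
$H^1(A_x,\QQ)$. An isogeny of fibrations means an isogeny of the abelian schemes over a dense
open subset. The following is in force throughout.

\begin{assumption}\label{standing}
The monodromy of $V$ is Zariski dense in $\Sp_{2n}$. Over the complement of a closed subset of
codimension two in $P$, the variety $X$ is smooth and the fibers are reduced.
\end{assumption}

In particular a very general $A_x$ is simple, with endomorphism ring $\ZZ$. Let $\Delta$ be the
union of the prime divisors around which $V$ has non-trivial monodromy. We use two facts, both
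local over the base.
\begin{enumerate}[(F1)]
\item The monodromy $T$ around a component of $\Delta$ is either unipotent with $\rk(T-1)=1$, or
of order $3$, $4$, or $6$ with $\rk(T-1)=2$ (\cite{HO,Ki}; cf.\ \cite{FWZ}, Lemma 2.2).
\item In codimension one, $\sigma$ identifies $T_P$ with the upper canonical extension of the
Hodge bundle $F^1V$, the one with residues in $(-1,0]$ (\cite{Ma,Sch,Ko}; cf.\ \cite{BS}, \S2).
\end{enumerate}
We also use Brylinski's theorem \cite{Br}: the Radon transform is an equivalence between perverse
sheaves on a projective space and on its dual, modulo constant sheaves.

The next condition is used only in \S\ref{exceptional}.

\begin{assumption}\label{integral}
There is a monodromy invariant lattice $\Lambda\subset V_x$ whose group of coinvariants is zero,
and on which $\theta$, suitably scaled, is integral of type $(1,1,1,1,d_5,\dots,d_n)$.
\end{assumption}

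\subsection{Sections over lines}\label{sections}
We recall \cite{FWZ}, Proposition 2.6, Lemma 2.7, and Lemmas 3.1--3.3. These are stated there for
manifolds. We indicate the proofs, to show that they use only what is listed in \S\ref{setting}.

For a general line $\ell\subset P$, the weight two Hodge structure $H^1(\ell,j_*V)$ has
$h^{2,0}=h^0(T_P|_\ell\otimes\omega_\ell)=1$ by (F2). Its $(2,0)$-part is spanned by the class of
$\sigma$, which is constant in $\ell$. Hence there is an orthogonal decomposition
\[
H^1(\ell,j_*V)=IH^1(P,V)\oplus W
\]
with $W$ of type $(1,1)$. The cup product and $\theta$ give, after a change of sign, a positive
definite form $(\ ,\ )$ on $W$. So the monodromy group $\Gamma$ of $W$ is finite. On the lines in a
general plane, $W$ is the non-constant part of the Radon transform of $V$. It is therefore
absolutely irreducible. (It is non-zero by \eqref{blowup} below.)

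Let $\tilde G$ be the normal $\Gamma$-cover of the Grassmannian of lines which trivializes $W$.
Put $m=n-1$. For a very general $x\in P$, let $\Sigma_x\cong\PP^m$ be the space of lines through
$x$, and $Y_x\subset\tilde G$ its inverse image. It is normal, and irreducible by the following.

\begin{lemma}[\cite{FWZ}, Lemma 3.1]\label{connected}
In an irreducible finite cover of the Grassmannian of lines in $\PP^N$, $N\geqslant2$, the inverse
image of the set of lines through a general point is irreducible.
\end{lemma}

Indeed, the Stein factorization of the map from the universal line to $\PP^N$ has a section over a
general line, so it is trivial by Bertini's theorem.

By the Lefschetz $(1,1)$-theorem, a multiple of each $s\in W$ is the class of a section of $A$ over
$\ell\cap P^\circ$. For $s$ in a suitable lattice these sections form rational maps $\nu_s$ from the
universal line over $\tilde G$ to $A$, additive and $\Gamma$-equivariant in $s$. Evaluation at $x$
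gives a rational map
\[
e_s:Y_x\dashrightarrow A_x .
\]
The scheme $A$ is a quotient of $T^*P^\circ$, and inherits its symplectic form. The pull-back of
this form by $\nu_s$ is regular on a smooth projective model. In fact, up to a scalar it is the
difference of the traces of $\sigma$ along a multisection of $X$ and along its translate by $\nu_s$.
A regular form on a $\PP^1$-bundle comes from the base, so we obtain a $2$-form $\sigma_s$ on the
smooth locus of $\tilde G$.

Write $P=\PP(U)$, $\ell=\PP(U_\ell)$, and $N=U/U_\ell$. Then $\sigma_s$ is a form on
$\Hom(U_\ell,N)$. It vanishes on $Y_x$ for all general $x\in\ell$, because $A_x$ is Lagrangian. So it
is given by a quadratic form $Q_s\in\Sym^2N^\vee$, and up to a scalar
\begin{equation}\label{differential}
de_s=Q_s:\ T_\ell Y_x\cong N\longrightarrow N^\vee\subset T_x^*P=\operatorname{Lie}A_x .
\end{equation}
Thus the invariant $1$-form on $A_x$ given by the direction of $\ell$ annihilates $de_s$ at $\ell$.
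On a resolution of $e_s$, it then vanishes on every curve lying over the point $\ell\in\Sigma_x$.
Since $A_x$ is simple, such curves are contracted. Therefore $e_s$ is a \emph{morphism} on $Y_x$.

\subsection{A non-linear component of the discriminant}\label{nonlinear}

\begin{proposition}\label{hyperplanes}
$\Delta$ is not a union of hyperplanes.
\end{proposition}

\begin{proof}
Assume that it is. Let $H=\{z=0\}$ be a component, with local monodromy $T$. For a flat multivalued
section $\delta$ of $V_\CC$, integration of $\sigma$ over $\delta$ gives a closed $1$-form
$\omega_\delta$. Choose an eigenvector $\delta\in\im(T-1)_\CC$ of $T$ which pairs non-trivially with
the limit of $F^1$. Near the points of $H$ that lie on no other component, we have
\[
\omega_\delta=d(z^\alpha u),\qquad 0<\alpha\leqslant1,
\]
with $u$ holomorphic and $u|_H\not\equiv0$. If $T$ has finite order, this holds with $\alpha<1$,
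because $\omega_\delta$ is closed and, by (F2), equals $z^{\alpha-1}$ times a holomorphic form. If
$T\delta'=\delta'+\delta$, then $\omega_{\delta'}-(2\pi i)^{-1}\log z\cdot\omega_\delta$ is
holomorphic. Its differential shows that $\omega_\delta|_H=0$, and we get $\alpha=1$.

Continuation along $H$ multiplies $\delta$ by a unit of $\ZZ$, $\ZZ[i]$, or $\ZZ[\zeta_3]$, according
to the type of $T$. The periods have moderate growth. Therefore, in homogeneous coordinates,
\[
u|_H=\prod_jf_j^{-p_j},\qquad \sum_jp_j\deg f_j=\alpha,
\]
where the $f_j$ are irreducible and the $p_j\neq0$ lie in $\frac12\ZZ$, $\frac14\ZZ$, or
$\frac16\ZZ$, respectively.

We claim that $p_j>0$. The lowest Hodge piece of the Hodge module $IC(V)$ is torsion free, so it is
contained in $T_P$ by (F2). The nearby cycles of $IC(V)$ along $H$ have as a subquotient the
intersection complex of the rank one local system dual to $\CC\delta$. Morphisms of mixed Hodge
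modules are strict for the Hodge filtration \cite{Sai}. So every local section of the lowest Hodge
piece of this subquotient is the leading coefficient $\alpha\,u\,v(z)|_H$ of $\omega_\delta(v)$, for
some vector field $v$. At the general point of $\{f_j=0\}$ that piece is generated by $f_j^{-p}$
with $0\leqslant p<1$. Hence $p_j\geqslant p\geqslant0$, as claimed.

The poles of $u|_H$ lie on the other components of $\Delta$, so the $f_j$ are linear. There are at
most five of them, since $\alpha<1$ in the last two cases. As $\dim H\geqslant5$, they have a common
zero $b\in H$. In affine coordinates centered at $b$, the leading term $z^\alpha u|_H$ is homogeneous
of degree zero.

Blow up $b$, and let $E=\{t=0\}$ be the exceptional divisor. Near a general point of the intersection
of $E$ with the strict transform of $H$, the vector $\delta$ is an eigenvector of both local
monodromies. The homogeneity just found shows that the restriction of $\omega_\delta$ to the slice
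$\{t=\varepsilon\}$ does not tend to zero with $\varepsilon$.

On the other hand, take a semistable model over a general point of $E$, after a base change, which
maps to a resolution of $X$. The cycle $\delta$ becomes invariant, so it is represented by loops in
the smooth locus of the central fiber. The limit in question is obtained by integrating over these
loops the restriction of $\sigma$ to the divisor over $E$. This divisor maps into $f^{-1}(b)$. Now
$R^2f_*\OO_X=R^2f_*\omega_X$ is torsion free \cite{Ko}, so the class $\bar\sigma\in H^2(X,\OO_X)$
vanishes in a neighborhood of $f^{-1}(b)$. Hence $\sigma$ pulls back to zero on every smooth
projective variety mapping into $f^{-1}(b)$ (this argument is due to Matsushita). The limit is
therefore zero, a contradiction.
\end{proof}

\subsection{The root system}\label{roots}
Consider a loop around the lines tangent to a non-linear component of $\Delta$. By the
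Thom--Sebastiani formula, its monodromy $g\in\Gamma$ acts on $\im(g-1)$ as $-T$ acts on $\im(T-1)$.
Replacing $g$ by $g^2$ if it has order $6$, we see from (F1) that $\Gamma$ contains a reflection, or
a plane rotation of order $3$ or $4$. Fix such an element $g$.

\begin{lemma}\label{root lemma}
Let $M\subset W$ be a $\Gamma$-stable lattice. There is a simply laced $\Gamma$-stable root system
$R\subset M$ which spans $W$, such that $2(w,\alpha)/(\alpha,\alpha)\in\ZZ$ for $w\in M$ and
$\alpha\in R$. The group $\pm\Gamma$ is transitive on $R$. If the components have type $E_6$ or
$E_7$, every Weyl orbit of minuscule weights of a component lies in a single $\Gamma$-orbit.
\end{lemma}

\begin{proof}
Let $R_g$ be the set of shortest non-zero vectors of $(g-1)M$, and put $R=\Gamma R_g$. It spans $W$
by irreducibility. If $g$ is a reflection, all the assertions are clear.

Let $g$ be a rotation with eigenvalue $\zeta$, and identify $(g-1)M$ with $\ZZ[\zeta]$. Then $R_g$ is
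the group of units, and $M$ projects to $(\zeta-1)^{-1}\ZZ[\zeta]$. This gives the integrality. A
vector $\beta\in R\setminus R_g$ projects to zero or to a shortest vector of the latter lattice. In
both cases, the reflection of $\beta$ in any $\alpha\in R_g$ lies in $\langle g\rangle\beta$. So $R$ is
a root system. If $g$ has order $3$, the same reasoning applies to minuscule weights. If $g$ has order
$4$, the vector $(1+i)/2$ is a weight whose norm is half that of a root, and a sum of root systems of
type $E_6$ or $E_7$ has no such weight.
\end{proof}

\section{Cup products on the space of lines through a point}\label{cup}

\subsection{Degree two}
We compute in the cohomology of a resolution of $Y=Y_x$. Let $h$ be the pull-back of the hyperplane
class of $\Sigma_x$. For a class $y$ of degree $2j$ put
\[
\langle y\rangle=\frac1{|\Gamma|}\int_Yy\,h^{m-j}.
\]
For $a\in V_x$ and $s\in W$ put $a_s=e_s^*a$. This is bilinear, and we extend it to real $s$. For a
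symplectic basis $a^i,b^i$ of $V_x$, the class
\[
\eta_s=e_s^*\theta=\sum_ia^i_sb^i_s
\]
is nef. We have $\langle\eta_s^j\rangle>0$ if and only if $\dim e_s(Y)\geqslant j$.

\begin{lemma}\label{degree two}
If $s$ runs through an orthonormal basis of $W_{\mathbb R}$, then
$\sum_sa_sb_s=\theta(a,b)\,h$. In particular $e_s$ is non-constant for $s\neq0$.
\end{lemma}

\begin{proof}
Over an open subset $\Sigma_x^\circ$ we have an exact sequence of local systems
\begin{equation}\label{residue}
0\to H^1(\ell,j_*V)\to H^1(\ell\setminus\{x\},j_*V)\to V_x\to0 .
\end{equation}
Its connecting map gives $\kappa:V_x\to H^1(\Sigma_x^\circ,W)$. The dual sequence, with middle term
$H^1(\ell,\{x\};j_*V)$, describes how the value at $x$ of a section moves in $A_x$. Hence
$a_s=\pm(\kappa(a),s)$.

The sum in the statement is $\Gamma$-invariant, so it is a multiple of $h$. We compute its degree on
the pencil $\PP^1$ of lines through $x$ in a general plane $\Pi$. Let $\tilde\Pi$ be the blow-up of
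$\Pi$ at $x$, with exceptional curve $E$. The Leray spectral sequence and the blow-up formula give
\begin{equation}\label{blowup}
H^1(\PP^1,j_*W)=IH^2(\tilde\Pi,V)=IH^2(\Pi,V)\oplus V_x\cdot[E],
\end{equation}
compatibly with the pairings, and $\kappa(a)=\pm a\cdot[E]$. As $E^2=-1$, the degree is
$\pm\theta(a,b)$. The sign is positive because $\eta_s$ is nef. Finally,
$s\mapsto\langle\eta_s\rangle$ is a non-zero invariant quadratic form on the irreducible
representation $W$, so it is definite.
\end{proof}

\subsection{Degree three}

\begin{lemma}\label{degree three}
Let $\tau:W\to W^{\otimes3}$ be $\Gamma$-equivariant, and write $\tau(s)=\sum t\otimes t'\otimes t''$.
There is an $\Sp$-equivariant map $\phi:V_x^{\otimes3}\to V_x$ such that
\[
\sum a_tb_{t'}c_{t''}=h\cdot\phi(a,b,c)_s\qquad(a,b,c\in V_x,\ s\in W).
\]
\end{lemma}

\begin{proof}
We follow \cite{FWZ}, Proposition 3.5. The blow-up of $P$ at $x$ is a $\PP^1$-bundle over $\Sigma_x$.
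By the decomposition theorem, $IH^3(\Sigma_x,W)$ is a summand of $IH^4(P,V)\oplus V_x$, compatibly
with the variation of $x$. Since the $e_s$ are morphisms, the left hand side comes from $H^3(Y)$. It
thus defines a map of local systems
\[
V^{\otimes3}\to\Hom_\Gamma(W,IH^3(Y))=IH^3(\Sigma_x,W).
\]
By Zariski density, $V^{\otimes3}$ has no constant constituent. The target contains $V$ at most once,
and $a\mapsto(s\mapsto ha_s)$ is a non-zero map from $V$ by Lemma \ref{degree two}.
\end{proof}

Let $W=W_1\oplus\dots\oplus W_k$ be an orthogonal decomposition whose summands are permuted by
$\Gamma$; we allow $k=1$. With $s$ running through an orthonormal basis of $W_1$, put
\[
q(a,b)=\sum_sa_sb_s,\qquad \eta=\sum_s\eta_s .
\]
By Lemma \ref{degree two}, $\langle q(a,b)\rangle=\theta(a,b)/k$ and $\langle\eta\rangle=n/k$.

\begin{proposition}\label{blocks}
There is a number $\lambda$ with $0\leqslant\lambda\leqslant1/k$ such that
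\begin{equation}\label{lambda}
q(a,b)\,c_s=\lambda\,\theta(a,b)\,h\,c_s\qquad(s\in W_1).
\end{equation}
If $\lambda=0$, then $e_s(Y)$ is a curve for $0\neq s\in W_1$. If $\lambda\neq0$, then $\eta^m\neq0$
and $\dim W_1\geqslant m$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{degree three} to the map which sends $s\in W_i$ to the tensor product of the metric
of $W_i$ with $s$. As $q$ is alternating, we get
\[
q(a,b)c_s=h\bigl(\lambda\theta(a,b)c_s+\mu\theta(a,c)b_s-\mu\theta(b,c)a_s\bigr).
\]
Multiply by $d_s$ and sum over $s$. If $\theta(a,c)=1$ and $b,d$ are orthogonal to $a,c$, this gives
\[
q(a,b)q(c,d)=\mu h\,q(b,d),\qquad q(a,b)q(d,c)=-\mu\theta(b,d)h\,q(a,c).
\]
Suppose $\mu\neq0$. Then $h\,q(b,d)=0$ for every pair with $\theta(b,d)=0$. In particular
$h\,q(a,b)=0$ above, so the first identity gives $h^2q(b,d)=0$ also when $\theta(b,d)=1$. This
contradicts $\langle q(b,d)\rangle=1/k$. Hence \eqref{lambda} holds.

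It follows that $\eta^2=n\lambda h\eta$. Since $\eta$ is nef, the Hodge index theorem gives
$0\leqslant\lambda\leqslant1/k$. If $\lambda=0$, then $\langle\eta_s^2\rangle=0$ for $s\in W_1$. If
$\lambda\neq0$, then $\eta^m\neq0$. Moreover $q(a,b)^m=(\lambda h)^{m-1}q(a,b)\neq0$ for
$\theta(a,b)=1$, while $q(a,b)$ is a sum of $\dim W_1$ commuting elements of square zero.
\end{proof}

\subsection{Classical root systems}

\begin{proposition}\label{classical}
If no $e_s(Y)$ is a curve, the components of $R$ have type $E_r$ with $n-1\leqslant r\leqslant8$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{blocks} to the spans of the components. We get $\lambda\neq0$, and the
components have rank at least $m\geqslant5$. In type $D_r$, $r\geqslant5$, the coordinate axes are
permuted by $\Gamma$, which contradicts the same proposition.

It remains to exclude type $A_r$. Let $s_0,\dots,s_r\in W_1$ be the weights of the standard
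representation, so $\sum s_i=0$. Write $a_i,\eta_i,e_i$ for $a_{s_i},\eta_{s_i},e_{s_i}$. The maps
$s_i-s_j\mapsto s_i^{\otimes3}-s_j^{\otimes3}$ on the components commute with all the automorphisms of
$R$. By Lemma \ref{degree three}, there is a constant $\nu$ with
\begin{equation}\label{type A}
a_ib_ic_i-a_jb_jc_j=\nu h\bigl(\theta(a,b)c+\theta(b,c)a+\theta(c,a)b\bigr)_{s_i-s_j}.
\end{equation}
The right hand side vanishes for holomorphic $a,b,c$. Hence $\bigwedge^3de_i=\bigwedge^3de_j$ at
every point.

Suppose these maps are non-zero. Then the $de_i$ have the same kernel at a general point, and the
kernel is zero because $\eta^m\neq0$. Two injective linear maps on a space of dimension greater than
$3$ with the same third exterior power differ by a cube root of unity. This root of unity defines an
endomorphism of the Hodge structure $H^1(A_x,\QQ)$, so it is $1$. Then $e_i-e_j$ is constant, contrary
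to Lemma \ref{degree two}.

Thus $\dim e_i(Y)\leqslant2$, and $\eta_i^2a_i=0$. Contracting \eqref{type A}, we get
\[
\eta_ia_i-\eta_ja_j=\nu'h(a_i-a_j)
\]
for a constant $\nu'$. Multiplication by $\eta_i^2$ gives $\eta_i^2\eta_ja_j=\nu'h\eta_i^2a_j$, and
hence
\[
0=\eta_i^2\eta_j^3=\nu'^2h^2\eta_i^2\eta_j .
\]
The sum of the $\eta_j$ is a positive multiple of $\eta$, and $\eta\,\eta_i^2=n\lambda h\eta_i^2$. So
$\nu'^2h^3\eta_i^2=0$. As $m\geqslant5$ and $e_i(Y)$ is not a curve, we get $\nu'=0$. Now $\eta_ia_i$ is
independent of $i$. Multiplying by $b_i$ and using $\sum b_i=0$, we obtain $\sum\eta_i^2=0$. So the
$e_i(Y)$ are curves, a contradiction.
\end{proof}

\section{Exceptional root systems}\label{exceptional}

\subsection{Integrality}
In this section we impose Assumption \ref{integral}. Let $M$ be the intersection of $W$ with the
image of $H^1(\ell,j_*\Lambda)$. It is an integral $\Gamma$-stable lattice; let $M^\vee\subset W$ be
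its dual.

\begin{lemma}\label{integrality}
If $O\subset M^\vee$ is a finite $\Gamma$-stable set and $j\leqslant4$, then
\[
\frac{(n-j)!}{n!}\sum_{s\in O}\langle\eta_s^j\rangle\in\ZZ .
\]
\end{lemma}

\begin{proof}
The group $H^2(\ell,j_*\Lambda)$ is the group of coinvariants of $\Lambda$, which is zero. So
\eqref{residue} is exact with coefficients in $\Lambda$. For $a\in\Lambda$, the resulting cocycle has
no component in the constant part $IH^1(P,V)$, because the classes in this part lift to flat sections
of the dual local system $H^1(\ell,\{x\};j_*V)$. The cocycle therefore takes values in $M$. Hence, for
$s\in M^\vee$ with stabilizer $\Gamma_s$, the class $a_s$ is integral on a dense open subset of
$Y/\Gamma_s$, and so on a resolution of $Y/\Gamma_s$.

The alternating $2j$-form $\langle a_sb_s\cdots\rangle$ on $V_x$ is monodromy invariant, so it is a
multiple of $\theta^j$. For $O=\Gamma s$, the number in the statement is thus equal to
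\[
\int_{Y/\Gamma_s}a^1_sb^1_s\cdots a^j_sb^j_s\,h^{m-j}.
\]
By assumption, we may choose the first four pairs of the symplectic basis in $\Lambda$.
\end{proof}

\subsection{Power sums}

\begin{proposition}\label{no E}
Under Assumption \ref{integral}, some $e_s(Y)$ is a curve.
\end{proposition}

\begin{proof}
Suppose not. Take $R$ from Lemma \ref{root lemma} for the lattice $M$. By Proposition \ref{classical},
it has $k$ components of type $E_r$. Let $W_1$ be the span of one of them. The number $\lambda$ of
Proposition \ref{blocks} is positive, and equals $1$ if $k=1$. The roots have norm $2c$, where $c$ is a
positive integer since $M$ is integral. Moreover $c^{-1}R\subset M^\vee$.

Define linear maps $\mu:\Sym^{2j}W_1\to H^{2j}$ by $\mu(s^{2j})=\eta_s^j$, and let $I\in\Sym^2W_1$ be
the metric. Apply the Laplacian of $W_1$ to the function $s\mapsto\eta_s^{j+1}$. For $j\geqslant1$, by
\eqref{lambda}, the terms with a second derivative of $\eta_s$ give $2n(j+1)\lambda h\eta_s^j$. The
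terms with two first derivatives give $-2j(j+1)\lambda h\eta_s^j$. The Laplacian of $s^{2j+2}$ is
$(2j+2)(2j+1)Is^{2j}$, so
\[
\mu(Ip)=\frac{n-j}{2j+1}\,\lambda h\,\mu(p)\qquad(p\in\Sym^{2j}W_1,\ j\geqslant1).
\]
For such $p$ put $\chi(p)=k\lambda^{1-j}\frac{(n-j)!}{n!}\langle\mu(p)\rangle$. Then
\begin{equation}\label{chi}
\chi(I)=1,\qquad \chi(Ip)=\frac{\chi(p)}{2j+1}\quad(1\leqslant j\leqslant4).
\end{equation}

Let $R_1$ be the component in $W_1$, rescaled to norm $2$. For $r=6,7$, let $\Omega$ be a Weyl orbit
of minuscule weights of $R_1$. For $O=R_1$ or $\Omega$, put $p_{2j}(O)=\sum_{s\in O}s^{2j}$ and
$x_j(O)=\chi(p_{2j}(O))\geqslant0$. By Lemma \ref{root lemma}, $\langle\eta_s^j\rangle$ is independent
of $s\in O$. The Hodge index inequalities for the nef classes $\eta_s$ and $h$, together with
$n\geqslant6$, give
\begin{equation}\label{concave}
x_3\leqslant\frac54\cdot\frac{x_2^2}{x_1},\qquad x_4\leqslant\frac43\cdot\frac{x_3^2}{x_2}.
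\end{equation}

Write $p_j=p_j(R_1)$ and $p_j'=p_j(\Omega)$. We have the identities
\[
\begin{array}{ll}
E_6:& p_2=24I,\ \ p_4=18I^2,\ \ p'_2=6I,\ \ p'_4=3I^2,\ \ p_6+6p_6'=30I^3;\\[3pt]
E_7:& p_2=36I,\ \ p_4=24I^2,\ \ p'_2=12I,\ \ p'_4=6I^2,\ \ p_6+2p_6'=30I^3,\\
 & p_8=10p_8'-28Ip_6'+105I^4;\\[3pt]
E_8:& p_2=60I,\ \ p_4=36I^2,\ \ p_6=30I^3,\ \ 4p_{10}=15Ip_8-315I^5 .
\end{array}
\]
The basic invariants have degrees $2,5,6,\dots$ for $E_6$, $2,6,8,10,\dots$ for $E_7$, and
$2,8,12,\dots$ for $E_8$. So it suffices to check the identities at the vectors in the following
table. It lists the absolute values of the non-zero inner products, with multiplicities in
parentheses.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|l|l}
&\text{norm of the vector}&\text{with }R_1&\text{with }\Omega\\ \hline
E_6&2&2\,(2),\ 1\,(40)&1\,(12)\\
&4/3&1\,(32)&\frac43\,(1),\ \frac23\,(10),\ \frac13\,(16)\\ \hline
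E_7&2&2\,(2),\ 1\,(64)&1\,(24)\\
&3/2&1\,(54)&\frac32\,(2),\ \frac12\,(54)\\
&4&2\,(20),\ 1\,(64)&2\,(4),\ 1\,(32)\\ \hline
E_8&2&2\,(2),\ 1\,(112)&\\
&4&2\,(28),\ 1\,(128)&
\end{array}
\]
Write $x_j=x_j(R_1)$ and $x'_j=x_j(\Omega)$. By \eqref{chi} and \eqref{concave}, we obtain
\[
\begin{array}{lll}
E_6:&(x_1,x_2,x_3)=(24,6,2-6x_3'),& x_3'\leqslant\frac5{24};\\[3pt]
E_7:&(x_1,x_2,x_3)=(36,8,2-2x_3'),& x_3'\leqslant\frac5{12},\quad x_4=1-4x_3'+10x_4';\\[3pt]
E_8:&(x_1,x_2,x_3)=(60,12,2),& 12x_5=5x_4-1 .
\end{array}
\]
In every case $0<x_3\leqslant2$. Lemma \ref{integrality} for $c^{-1}R$ says that $\lambda^2c^{-3}x_3$ is
an integer. Since $\lambda\leqslant1/k$, this forces $c=k=\lambda=1$. The integral lattice $M$ lies
between the root lattice and the weight lattice, so it is the root lattice, and $\Omega\subset M^\vee$.
The same lemma for $\Omega\cup-\Omega$ gives $2x_3'\in\ZZ$. Hence $x'_3=0$ and $x_3=2$.

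For $E_6$ this contradicts \eqref{concave}, which gives $x_3\leqslant\frac{15}8$. For $E_7$ we get
$x_4\geqslant1$, while \eqref{concave} gives $x_4\leqslant\frac23$. For $E_8$ the integer $x_4$ is at
most $\frac49$, so it is zero, and then $x_5<0$. All three cases are impossible.
\end{proof}

\section{The symplectic surface}\label{surface}

\subsection{Statement}
Let $S$ be a projective surface with at most rational double points, whose minimal resolution
$\tilde S$ is a K3 or abelian surface. Let $\iota$ be the identity or an anti-symplectic involution. A
superscript $-$ denotes the anti-invariant part if $\iota\neq1$, and the whole space if $\iota=1$.

\begin{theorem}\label{main}
Let $f$ satisfy Assumption \ref{standing}. Let $n\geqslant10$, or let $n\geqslant6$ and Assumption
\ref{integral} hold. Then there are $(S,\iota)$ as above, an $\iota$-linearized ample line bundle $H$,
and an identification of $P$ with the base point free system $\PP(H^0(S,H)^\iota)$ of curves $C_x$,
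such that
\[
V_x\cong\Ker\bigl(H_1(C_x,\QQ)\to H_1(\tilde S,\QQ)\bigr)^-
\]
as variations of Hodge structure on a dense open subset of $P$.
\end{theorem}

\subsection{A surface in the dual space}
By Propositions \ref{classical} and \ref{no E}, we can fix $s$ such that $e_s(Y_x)$ is a curve. By
\eqref{differential}, $Q_s$ has rank one. Its image is a point of $\PP(N^\vee)\subset P^\vee$, which
defines a rational map $y:\tilde G\dashrightarrow P^\vee$.

\begin{lemma}\label{dual surface}
The image of $y$ is dense in a non-degenerate surface $B\subset P^\vee$. There is an irreducible
complex local system $\LL$ with finite monodromy on an open subset of $B$, such that $IC(V_\CC)$ is the
non-constant part of the Radon transform of $IC_B(\LL)$.
\end{lemma}

\begin{proof}
For a general $x\in\ell$, the point $y(\ell)$ is the tangent direction of the curve $e_s(Y_x)$ at
$e_s(\ell)$. Hence $dy$ kills the kernel of $de_s$. For two choices of $x$, these kernels span the
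subspace $\Hom(U_\ell,\Ker Q_s)$, which has codimension two. So $\dim B\leqslant2$. The curve
$e_s(Y_x)$ generates $A_x$, so $y(Y_x)$ is a curve spanning the hyperplane $x^\perp\subset P^\vee$. As
$x$ is general, $B$ is a non-degenerate surface.

Let $S'$ be the normalization of $B$ in the function field of $\tilde G$, and $C'_x\subset S'$ the
inverse image of $x^\perp$. A general fiber of $\tilde G\dashrightarrow S'$ is irreducible of dimension
$2n-4$. It is therefore a finite cover of the Grassmannian of lines in a hyperplane of $P$. By Lemma
\ref{connected}, the general fiber of $Y_x\dashrightarrow C'_x$ is irreducible, and $de_s$ vanishes on
it. So $e_s$ factors through $C'_x$, and $V$ embeds in the variation $H^1(C'_x)$. Decompose the direct
image of $\CC$ from $S'$ to $B$ into irreducible local systems, and apply Brylinski's theorem.
\end{proof}

Let $\hat S\to B$ be a smooth equivariant model of the Galois cover defined by $\LL$. Let $K$ be its
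canonical divisor and $L$ the pull-back of $\OO(1)$, so that $U\subset H^0(L)$. A superscript $\LL$
denotes the multiplicity space that corresponds to $\LL$.

\begin{lemma}\label{adjoint}
$H^0(K)^\LL$ is spanned by one element $\omega$, and $H^0(K+L)^\LL=\omega\cdot U$.
\end{lemma}

\begin{proof}
The universal curve $p:\mathcal C\to P$ is a smooth divisor in $\hat S\times P$. Adjunction gives
\[
0\to H^0(K)\otimes\OO\to H^0(K+L)\otimes\OO(1)\to p_*\omega_{\mathcal C/P}\to H^1(K)\otimes\OO\to0 .
\]
In codimension one, $p_*\omega_{\mathcal C/P}$ is the upper canonical extension of the Hodge bundle
\cite{Ko}. The last map is the projection to the constant part. By (F2), the $\LL$-part of its kernel
has rank $n$ and degree $n+1$. Hence $h^0(K+L)^\LL=n+1$ and $h^0(K)^\LL=1$.
\end{proof}

\begin{proposition}\label{rank one}
$B$ is not a cone, and $\LL$ has rank one and order at most two.
\end{proposition}

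\begin{proof}
Let $d=\rk\LL$ and $e=\deg B\geqslant n-1\geqslant5$. First suppose that $B$ is covered by lines. It is
then the birational image of a $\PP^1$-bundle $\tilde B$ over a curve, which we may assume to be
dominated by $\hat S$. Let $\rho$ be a general ruling and $\Phi\subset\hat S$ its inverse image.
Restricting $\omega$, we see that $H^0(K_\Phi)^\LL\neq0$, so $\LL$ is non-trivial on $\rho$. The
invariants along the rulings form a local subsystem of $\LL$, so they vanish.

Suppose that $B$ is a cone, and let $\Sigma\subset\tilde B$ be the contracted section. Near a general
hyperplane through the vertex, the hyperplane sections degenerate to $\Sigma+\rho_1+\dots+\rho_e$. Let
$T$ be the local monodromy of $V$ there. Assume that the monodromy of $\LL$ around $\Sigma$ has an
eigenvalue $\zeta\neq1$. The $\zeta$-part of the nearby cycles along $\Sigma$ is a local system with
non-trivial scalar monodromy at the $e$ points $\Sigma\cap\rho_i$. Its parabolic cohomology has
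dimension at least $e-2\geqslant3$. It is a subquotient of $V_\CC$ on which $T$ has no eigenvalue $1$,
contrary to (F1). So $\LL$ is unramified along $\Sigma$. Then the weight zero part of the limit
cohomology surjects onto the cokernel of
\[
H^0(\Sigma,j_*\LL)\to\bigoplus_i\LL_{\Sigma\cap\rho_i},
\]
because $\LL$ has no invariants on $\rho_i$. Hence $\rk(T-1)\geqslant d(e-1)\geqslant4$, again contrary
to (F1).

So $B$ is not a cone. A curve on $\tilde B$ is then not contained in every hyperplane section through
a general ruling, so $L-\rho$ is nef. It is big, since $(L-\rho)^2=e-2$. By the Kawamata--Viehweg
vanishing theorem, the restriction
\[
\omega\cdot U=H^0(K+L)^\LL\to H^0(K_\Phi+L)^\LL
\]
is surjective. Its image has dimension $2$, and its target has dimension
$h^0(K_\Phi)^\LL+d\geqslant1+d$. Hence $d=1$.

If $B$ is not covered by lines, its dual variety is a hypersurface. The vanishing cycles at a general
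tangent hyperplane form a copy of the fiber of $\LL$, with trivial monodromy. So the monodromy $T$ of
$V$ around the dual variety is unipotent with $\rk(T-1)=d$, and $d=1$ by (F1).

Finally, $V$ determines $\LL$ by Brylinski's theorem. So $\LL$ is isomorphic to its complex conjugate,
and has order at most two.
\end{proof}

\subsection{The canonical class}
Let $S$ be the normalization of $B$ in the cover of degree one or two defined by $\LL$. Let $\iota$
generate its Galois group, and let $\tilde S$ be the minimal resolution. We now write $K$ and $L$ for
the divisors on $\tilde S$. We call a curve \emph{exceptional} if it has $L$-degree zero. We know that
\begin{equation}\label{sections of K+L}
H^0(K+L)^-=\omega\cdot U,
\end{equation}
that $L^2\geqslant5$, and that $L^2\geqslant10$ if $\iota\neq1$.

\begin{proposition}\label{trivial}
Every component of the divisor of $\omega$ is exceptional.
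\end{proposition}

\begin{proof}
Let $Z$ be a non-exceptional component and $z\in Z$ a general point. If $z$ is a base point of $K+L$,
put $\xi=\{z\}$. Otherwise $\iota\neq1$ by \eqref{sections of K+L}, and $\iota z\neq z$ because invariant
sections of $K+L$ vanish along fixed curves. In this case put $\xi=\{z,\iota z\}$; these two points are
not separated by $K+L$. We note that
\begin{equation}\label{not covered}
\tilde S\text{ is not covered by curves of $L$-degree at most }|\xi| .
\end{equation}
Indeed, such curves are not rational, since $p_g>0$. So they would be double covers of lines, with
$|\xi|=2$. Then $S/\iota$ is covered by lines and $K+L$ has no invariant section. This makes $z$ a base
point, a contradiction.

\emph{Step 1.} We apply Reider's theorem and its proof \cite{Re}. There are a rank two bundle
$\mathcal E$ of determinant $L$ with a section vanishing exactly on $\xi$, an effective divisor
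$D\supset\xi$, and an exact sequence
\[
0\to\OO(L-D)\to\mathcal E\to\mathcal I_{\xi'}(D)\to0
\]
with $\xi'$ finite. Moreover, either $LD=|\xi|$ and $D^2=0$, or $LD<|\xi|$. The second case does not
occur: $z$ lies on no exceptional curve, and a curve of degree one cannot contain two points with the
same image in $B$.

Comparing second Chern classes, we get $\xi'=\emptyset$. So the section of $\mathcal E$ restricts to a
section of $\OO_D(L-D)$ with zero scheme $\xi$. A general element of $U$ vanishing at $z$ gives a
section of $\OO_D(L)$ with the same zero scheme, since $LD=|\xi|$. Hence $\OO_D(D)\cong\OO_D$, and in
particular $D$ is nef. By \eqref{not covered}, $D$ contains $Z$.

If $D'$ is constructed in the same way from another non-exceptional component $Z'$, or if $D'=\iota D$,
the Hodge index theorem gives
\[
2DD'=(D+D')^2\leqslant(LD+LD')^2/L^2<2 .
\]
Therefore $DZ'=0$, and $\iota D$ is numerically equivalent to $D$.

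\emph{Step 2.} Suppose $KD=0$. By the classification of surfaces, $D$ is supported on fibers of an
elliptic fibration, and each of its connected components is a rational multiple of a fiber. The normal
bundle of the reduction of a fiber of multiplicity $a$ has order $a$. Since $\OO_D(D)$ is trivial, these
multiples are integers. A general fiber thus has degree at most $|\xi|$, contrary to
\eqref{not covered}.

\emph{Step 3.} Hence $KD>0$. By Step 1, there is an exceptional curve $F$ along which $\omega$ vanishes,
with $DF>0$. Let $b\in B$ be its image. Let $M_b$ be the fixed part of the system of hyperplane sections
through $b$; it contains every curve over $b$. The divisor $L-M_b$ is nef, and it is big because $B$ is
not a cone. So
\[
0<(L-M_b)D=|\xi|-M_bD .
\]
It follows that $|\xi|=2$ and $M_bD=1$. Thus $F$ is the only curve over $b$ with $DF>0$, we have $DF=1$,
and $F$ has multiplicity one in $M_b$. By uniqueness $\iota F=F$. An invariant function vanishes to even
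order along a fixed curve, so $\iota$ acts non-trivially on $F$.

Let $\Theta$ be the $\QQ$-divisor supported over $b$ such that $D+\Theta$ is orthogonal to all the curves
over $b$. It is effective and $\iota$-invariant. Denote its coefficient along $F$ by $1/v$. Then
\[
1/v=(D+\Theta)^2\leqslant4/L^2,
\]
so $v>2$. Put $G=v\Theta$. The divisor $M_b-G$ does not contain $F$, and has non-positive degree on the
other curves over $b$, so it is effective. As $GF=-v$, it follows that $L-G$ is nef and big.

Write $\lfloor G\rfloor=F+G'$. The Kawamata--Viehweg vanishing theorem for $\QQ$-divisors on a surface
gives $H^1(K+L-F-G')=0$. Hence every section of $(K+L-G')|_F$ lifts to $\tilde S$. This line bundle has
degree
\[
2p_a(F)-2-\lfloor G\rfloor F\ \geqslant\ 2p_a(F)-2+v\ >\ 2p_a(F).
\]
So it separates a general point of $F$ from its conjugate, and both eigenspaces of $\iota$ on its
sections are non-zero. We obtain an anti-invariant section of $K+L$ which does not vanish along $F$.
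This contradicts \eqref{sections of K+L}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
By Proposition \ref{trivial}, $\omega$ trivializes the canonical sheaf of $S$, and it is regular on
$\tilde S$. So $S$ has at most rational double points, $K\sim0$, and $\tilde S$ is a K3 or abelian
surface. If $\iota\neq1$, then $\iota^*\omega=-\omega$. Let $H$ be the pull-back of $\OO(1)$ by the
finite morphism $S\to B$. Dividing \eqref{sections of K+L} by $\omega$, we get $U=H^0(S,H)^\iota$. The
description of $V$ is Lemma \ref{dual surface}. It respects the Hodge structures, since an absolutely
irreducible local system underlies at most one polarizable rational variation of a given weight.
\end{proof}

\subsection{Relation with the Hilbert scheme}

\begin{corollary}\label{hilb}
In the situation of Theorem \ref{main}, the following hold.
\begin{enumerate}[\rm (1)]
\item There is a dominant rational map $\Hilb^n(\tilde S)\dashrightarrow A$. In particular, if $f$ has a
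rational section, then $X$ is dominated by $\Hilb^n(\tilde S)$.
\item If a resolution $\tilde X$ has $h^{2,0}=1$, the transcendental parts of $H^2(\tilde X,\QQ)$ and
$H^2(\tilde S,\QQ)$ are isomorphic Hodge structures. In particular their rank is at most $21$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) General points $z_1,\dots,z_n$ lie on a unique curve $C_x$. Send them to the image in $A_x$ of the
degree zero class $H^2\sum z_i-nH|_{C_x}$. The map is dominant, since $C_x$ generates the
$n$-dimensional abelian variety $A_x$.

(2) The transcendental part of $H^2(\tilde X,\QQ)$ is a simple Hodge structure, and it restricts to zero
on a general fiber. The class of $\sigma$ in $H^1(\ell,j_*V)$ is non-zero, so the transcendental part
embeds in this group. By the theorem, this group is a summand of the second cohomology of the blow-up
of $\tilde S$ at the base points of the pencil $\ell$.
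\end{proof}

\begin{remark}\label{sharp}
Laza, Sacc\`a, and Voisin \cite{LSV} compactify the family of intermediate Jacobians of the hyperplane
sections of a general cubic fourfold to a Lagrangian fibration of a smooth tenfold over $\PP^5$. The
lattice $H_1(A_x,\ZZ)$ is unimodular and is generated by vanishing cycles, and Assumptions
\ref{standing} and \ref{integral} hold. Here $V$ is the Radon transform of the constant sheaf on the
cubic fourfold. By Brylinski's theorem, it is not the Radon transform of a sheaf supported on a
surface. So Theorem \ref{main} fails for $n=5$. The root system is $E_6$, and the first inequality of
\eqref{concave} becomes $x_3\leqslant\frac43\cdot\frac{6^2}{24}=2$, which is an equality.
\end{remark}

\end{document}
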